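# The endpoint affine Stein–Tomas inequality for convex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endpoint Stein–Tomas inequality with affine surface measure for every convex surface in $\mathbb R^3$. The constant is absolute, and no smoothness or curvature assumption is made. We also prove it in every dimension for smooth convex hypersurfaces of finite type, uniformly for convex polynomials of bounded degree, and in $\mathbb R^3$ for all polynomial and compact analytic surfaces.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and $\phi:\Omega\to\mathbb R$. Put
$$\Gamma(\xi)=(\xi,\phi(\xi)),\qquad H=|\det D^2\phi|,\qquad d\mu=H^{1/(n+2)}d\xi .$$
We identify $\mu$ with its image on the graph. This is the affine surface measure $|\kappa|^{1/(n+2)}d\sigma$, where $\kappa$ is the Gaussian curvature. The *$L^2$ affine restriction problem* asks when
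$$\|\hat f\|_{L^2(\mu)}\le C\|f\|_{L^{p_n}(\mathbb R^{n+1})},\qquad p_n=\frac{2(n+2)}{n+4},\tag{1}$$
holds for Schwartz functions $f$, and when $C$ can be taken independent of the surface. For a compact smooth hypersurface with $\kappa\ne0$, (1) is the Stein–Tomas theorem.

### Previous results

* For $n=1$, Sjölin [Sj] proved (1) for all convex curves with an absolute constant. The analogous question for convex surfaces goes back to Carbery and Ziesler [CZ], who related it to the affine isoperimetric inequality.
* For $n=2$, (1) is known for certain convex surfaces of revolution [AS, CKZ1], for homogeneous polynomials [CKZ2], and for mixed homogeneous polynomials [Pa]. Stovall [St] treated radial polynomials with nonnegative coefficients in all dimensions.
* Oberlin [Ob] proved a weak-type $L^{4/3}$ estimate under a bounded multiplicity hypothesis, which polynomials satisfy. For $n=2$ it is the weak-type form of (1).
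* For $n=2$, Li [Li] proved (1) for all compact smooth surfaces with $H^{1/4}$ replaced by $H^{1/4+\varepsilon}$. He showed that $\varepsilon=0$ fails for an oscillating smooth surface. He left open whether the loss is needed for convex surfaces of finite type or for polynomials.
* Lee and Oh [LO] proved (1) for analytic convex hypersurfaces of finite type when $n=2,3$, and a non-endpoint version when $n=4$. They use the optimal decay of $\widehat{\kappa^{1/2}\sigma}$, which is false in general for $n\ge5$ [CDMM].

### New results

For a nonsmooth convex function, $D^2\phi$ denotes the Alexandrov Hessian, which exists almost everywhere.

**Theorem A.** *There is an absolute constant $C$ such that, for every open convex $\Omega\subset\mathbb R^2$ and every convex $\phi:\Omega\to\mathbb R$,*
$$\Big(\int_\Omega|\hat f(\xi,\phi(\xi))|^2(\det D^2\phi(\xi))^{1/4}\,d\xi\Big)^{1/2}\le C\|f\|_{L^{4/3}(\mathbb R^3)} .$$

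The same therefore holds on the boundary of every convex body in $\mathbb R^3$, since six graphs cover it up to a null set.

A hypersurface has *finite type* if every tangent line has finite order of contact.

**Theorem B.** *Let $n\ge2$.*

1. *Inequality (1) holds on every compact subset of a smooth convex hypersurface of finite type in $\mathbb R^{n+1}$.*
2. *If $\phi$ is a convex polynomial on $\Omega=\mathbb R^n$, then (1) holds with $C$ depending only on $n$ and $\deg\phi$.*

A map has *generic multiplicity at most $m$* if almost every point has at most $m$ preimages.

**Theorem C.** *Let $n\ge2$ and $\phi\in C^2(\Omega)$. Suppose that $\nabla\phi$ and*
$$\Psi(\xi_0,\dots,\xi_n)=\big(\Gamma(\xi_0)-\Gamma(\xi_i)\big)_{i=1}^n$$
*have generic multiplicity at most $m$. Then*
$$\|\hat f\|_{L^{4n/(n+2)}(\mu)}\le C_{n,m}\|f\|_{4/3}.$$
*In particular, for $n=2$, (1) holds for every real polynomial, with $C$ depending only on the degree, and on every compact piece of a real-analytic surface.*

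The multiplicities are bounded for polynomials by Bézout's theorem, and locally for analytic functions by Gabrielov's finiteness theorem [Ga].

Theorem A is the surface analogue of Sjölin's theorem at the Stein–Tomas exponent. Theorems B and C answer both of Li's questions. Theorem C is a short deduction from an inequality of Oberlin, whereas Theorems A and B need new arguments. For $n\ge3$ we do not settle (1) for arbitrary convex hypersurfaces or for nonconvex polynomials.

### Method

Convexity does not bound the multiplicity of $\Psi$, so Oberlin's argument does not give Theorem A. We use instead the fact that the vertices of an intersection of three convex sets have disjoint normal cones. We combine this with a broad–narrow decomposition, in the spirit of [BG], according to the area of convex sets of gradients. The narrow part adapts Oberlin's Jacobian argument. The broad part is a nonlinear Loomis–Whitney argument; compare [BCW, KS].

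For Theorem B we do not estimate the Fourier transform of the nonsmooth weight. We use the positivity of $|\hat f|^2$ to majorize $\mu$ by a sum of smooth functions with vanishing moments, supported off the surface.

Throughout, $\hat f(\zeta)=\int f(x)e^{-2\pi ix\cdot\zeta}dx$.

## 2. From sets to functions

For $G\subset\Omega\times\Omega$ of finite $\mu\times\mu$ measure, let $\rho[G]$ be the density of the image of $(\mu\times\mu)|_G$ under $(a,b)\mapsto\Gamma(b)-\Gamma(a)$. The density exists because this map is a submersion where $\nabla\phi(a)\ne\nabla\phi(b)$, hence $\mu\times\mu$-almost everywhere.

Put $\rho_E=\rho[E\times E]$ and $u_E=\widehat{1_E\mu}$. Then $\|\rho_E\|_1=\mu(E)^2$. If $\rho_E,\rho_{E'}\in L^2$, Plancherel's theorem gives
$$\|1_E\mu*1_{E'}\mu\|_2^2=\|u_Eu_{E'}\|_2^2=\int\rho_E\rho_{E'} .$$
The next lemma uses the usual atomic decomposition, as in [KT].

**Lemma 1.** *Let $1<r\le2$, and let the sets $\Omega_k$, $k\in\mathbb Z$, partition $\{H>0\}$. Suppose that, for some $c>0$,*
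$$\Big(\int\rho_E\rho_{E'}\Big)^{1/2}\lesssim 2^{(j+j')/r}\,2^{-c|j-j'|-c|k-k'|}$$
*whenever $E\subset\Omega_k$, $E'\subset\Omega_{k'}$, $\mu(E)\le2^j$ and $\mu(E')\le2^{j'}$. Then $\|\hat f\|_{L^{r'}(\mu)}\lesssim\|f\|_{4/3}$.*

*Proof.* Let $g\in L^r(\mu)$ be simple and supported in finitely many $\Omega_k$. Let $g_k^*$ be the decreasing rearrangement of $g1_{\Omega_k}$. Put
$$c_{jk}=g_k^*(2^{j-1}),\qquad E_{jk}=\{\xi\in\Omega_k:\ g_k^*(2^j)<|g(\xi)|\le c_{jk}\}.$$
Then $|g|\le\sum c_{jk}1_{E_{jk}}$, $\mu(E_{jk})\le2^j$, and $\sum 2^jc_{jk}^r\lesssim\|g\|_r^r$. By positivity and Schur's test,
$$\|\widehat{g\mu}\|_4^2=\|g\mu*g\mu\|_2\lesssim\sum_{j,k}(2^{j/r}c_{jk})^2\lesssim\|g\|_r^2 .$$
Duality finishes the proof. ∎

**Proof of Theorem C.** Under the stated hypotheses, Oberlin [Ob] shows in the proof of his theorem that
$$\|\rho_E\|_{L^{n+1,\infty}}\le C_{n,m}\,\mu(E)^{n/(n+1)}$$
for all Borel sets $E$. Interpolating with the $L^1$ identity gives $\|\rho_E\|_s\lesssim\mu(E)^{e(s)}$ for $1\le s<n+1$. Here $e(s)$ is a strictly increasing affine function of $1/s$, and $e(2)=(3n-2)/(2n)$. Thus, for some $c>0$,
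$$\int\rho_E\rho_{E'}\le\|\rho_E\|_{5/3}\|\rho_{E'}\|_{5/2}\lesssim\mu(E)^{e(2)+c}\mu(E')^{e(2)-c}.$$
The same holds with $E$ and $E'$ interchanged. Apply Lemma 1 with a single $\Omega_k$ and $r=4n/(3n-2)$. ∎

## 3. Convex surfaces: one level of curvature

In Sections 3 and 4, $n=2$, $\phi$ is convex, and all implicit constants are absolute.

We may assume that $\phi$ is smooth. Indeed, on relatively compact convex subsets of $\Omega$, the mollifications of $\phi$ are convex and converge to $\phi$, and their Hessians converge almost everywhere to $D^2\phi$. Fatou's lemma then gives the general case.

All subsets of $\Omega$ below are Borel subsets of $\{H>0\}$. Write
$$v=\nabla\phi,\qquad N=(-v,1),$$
$$D(a,b,c)=|\det(N(a),N(b),N(c))|=|\det(v(b)-v(a),\,v(c)-v(a))|.$$
If $v(a)=v(b)$ with $a\ne b$, then $\phi$ is affine on $[a,b]$, so $H(a)=0$. Thus $v$ is injective on $\{H>0\}$, and
$$\int_{v^{-1}(V)}H\le|V|.\tag{2}$$
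We also use the following elementary fact about planar convex sets $V$:
$$|\det(y,y')|\le2|V|\qquad(y,y'\in V-V).\tag{3}$$

### 3.1. Three convex surfaces

**Lemma 2.** *Fix $w_1,w_2,w_3\in\mathbb R^3$ and signs $\epsilon_1,\epsilon_2,\epsilon_3$. Consider the points $z$ that can be written as*
$$z=w_i+\epsilon_i\Gamma(q_i)\quad(i=1,2,3),\qquad D(q_1,q_2,q_3)\ne0.$$
*The open cones $\{\sum t_i\epsilon_iN(q_i):t_i>0\}$ belonging to distinct points $z$ are disjoint. Consequently:*

*(a) If all $\epsilon_i=1$, the open triangles with vertices $v(q_1),v(q_2),v(q_3)$ are disjoint.*

*(b) For $L\in GL_3(\mathbb R)$ and $\eta>0$, at most $O(1/\eta)$ of the points satisfy*
$$|\det(LN(q_1),LN(q_2),LN(q_3))|\ge\eta\prod_i|LN(q_i)|.$$

*Proof.* Let $z\ne\tilde z$ be two such points. Convexity gives
$$\epsilon_iN(q_i)\cdot(\tilde z-z)=N(q_i)\cdot(\Gamma(\tilde q_i)-\Gamma(q_i))\ge0 .$$
Since the $N(q_i)$ are independent, one of these inequalities is strict. So $y\cdot(\tilde z-z)>0$ for every $y$ in the cone of $z$. By symmetry the opposite inequality holds on the cone of $\tilde z$. This proves disjointness, and (a) follows.

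For (b), the simplices with vertices $0$ and $\epsilon_iLN(q_i)/|LN(q_i)|$ have disjoint interiors, lie in the unit ball, and have volume at least $\eta/6$. ∎

For $z\in\mathbb R^3$, define a measure on the curve of pairs $(a,b)$ with $\Gamma(b)-\Gamma(a)=z$ by
$$d\omega_z=\frac{d\mathcal H^1(a)}{|v(b)-v(a)|}.$$
The coarea formula gives $\int\omega_z(G)\,dz=|G|$.

A *labelling* of three pairs $(a_i,b_i)$ names one member of each pair $p_i$ and the other $q_i$. There are eight labellings. If all three pairs have difference $z$, then $z=\epsilon_i(\Gamma(q_i)-\Gamma(p_i))$, with signs determined by the labelling.

Fix a labelling, and let $\mathcal S$ be a set of such triples of pairs on which $D(q_1,q_2,q_3)>0$. Then
$$\int\omega_z^{\otimes3}(\mathcal S)\,dz=\iiint\sum_z\frac{1_{\mathcal S}}{D(q_1,q_2,q_3)}\,dp_1\,dp_2\,dp_3 .\tag{4}$$
The sum runs over the solutions $z$ of $z=\epsilon_i(\Gamma(q_i)-\Gamma(p_i))$, $i=1,2,3$. Lemma 2 applies to these solutions.

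To verify (4), write $z=(z',z_3)$ and put $g_i=z_3-\epsilon_i(\phi(p_i+\epsilon_iz')-\phi(p_i))$. Both sides equal
$$\int1_{\mathcal S}\,\delta(g_1)\delta(g_2)\delta(g_3)\,dz\,dp_1\,dp_2\,dp_3 .$$
On the left we integrate first in the $p_i$. On the right we integrate first in $z$, using $\nabla_zg_i=N(q_i)$.

### 3.2. The narrow and broad estimates

For the rest of Section 3, assume that $H\ge1$ on $E$ and $|E|\le1$. Put $E_V=E\cap v^{-1}(V)$ and
$$\theta(M)=\sup\{|E_V|:\ V\text{ convex},\ |V|\le M\}.$$
By (2), $\theta(M)\le\min(M,1)$. Cutting a convex set by parallel lines shows that $\theta(kM)\le k\theta(M)$ for $k\in\mathbb N$.

Define
$$r(z)=\omega_z(E\times E),\qquad r_M(z)=\sup_V\omega_z(E_V\times E_V),$$
where $V$ runs over compact convex polygons with rational vertices and $0<|V|<M$. Then $\int r\le1$, and $r_M\uparrow r$ as $M\to\infty$.

**Lemma 3 (narrow estimate).** *For $F\subset\mathbb R^3$ and $M>0$,*
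$$\int_Fr_M\lesssim\theta(M)+M^{-1/2}|F|.$$

*Proof.* Choose polygons $V_z$ measurably so that $\omega_z(E_{V_z}\times E_{V_z})\ge r_M(z)/2$ almost everywhere. Let $G$ be the set of $(a,b)\in E^2$ such that $z=\Gamma(b)-\Gamma(a)\in F$ and $v(a),v(b)\in V_z$. It suffices to bound $I=|G|$.

By Cauchy–Schwarz, the triples $(a,b,c)$ with $(a,b),(a,c)\in G$ have measure at least $I^2$. Suppose that $D(a,b,c)\le30M$ and $|v(c)-v(a)|\le|v(b)-v(a)|$. Then $v(c)$ lies in a rectangle of area $120M$ determined by $a$ and $b$. By symmetry in $b$ and $c$, the triples with $D\le30M$ therefore have measure at most $2I\theta(120M)$.

If $I\le4\theta(120M)$ we are done. Otherwise the set $T$ of triples with $D>30M$ has measure at least $I^2/2$. The map
$$(a,b,c)\mapsto(\Gamma(b)-\Gamma(a),\ \Gamma(c)-\Gamma(a))$$
has Jacobian $D(a,b,c)$. We claim that it is at most four-to-one on $T$. The area formula then gives $15MI^2\le4|F|^2$, as required.

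Fix a point $(z,\tilde z)$ of the image, and write $V=V_z$, $V'=V_{\tilde z}$. Choose $y\in V-V$ and $y'\in V'-V'$ maximizing $P=|\det(y,y')|$. Then $m=M/P<1/30$. Use affine coordinates with basis $y,y'$ and origin in $V\cap V'$. By maximality and (3),
$$V-V\subset[-1,1]\times[-2m,2m],\qquad V'-V'\subset[-2m,2m]\times[-1,1].$$

For a triple of $T$ in this fibre, put
$$x=v(a),\qquad v(b)-x=(\alpha,\beta),\qquad v(c)-x=(\beta',\alpha').$$
Then $x\in[-2m,2m]^2$, $|\beta|,|\beta'|\le2m$, $|\alpha|,|\alpha'|\le1$, and $|\alpha\alpha'-\beta\beta'|>30m$. Hence $|\alpha|,|\alpha'|>29m$.

Suppose that $\alpha,\alpha'>0$. Write
$$(4m,4m)-x=t(\alpha,\beta)+t'(\beta',\alpha').$$
Both coordinates of the left side lie in $[2m,6m]$. By Cramer's rule,
$$0<t<\frac{7m\alpha'}{\alpha\alpha'/2}<\frac12,$$
and likewise $0<t'<1/2$. Thus the open triangle with vertices $v(a),v(b),v(c)$ contains $(4m,4m)$.

For the other signs of $\alpha,\alpha'$, it contains the corresponding point $(\pm4m,\pm4m)$. These four points depend only on $(z,\tilde z)$, so Lemma 2(a) proves the claim. ∎

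**Lemma 4 (broad estimate).** *For $M>0$,*
$$\int(r_{2M}-r_M)^3\lesssim\theta(M)/M .$$

*Proof.* Fix $z$ with $r(z)<\infty$ and $\lambda=r_{2M}(z)-r_M(z)>0$. Choose a polygon $V$ with $|V|<2M$ and
$$\omega_z(E_V\times E_V)>r_M(z)+\lambda/2 .$$
Let $\eta$ be a small absolute constant. By John's theorem, $V$ is a union of $k=O(\eta^{-2})$ compact cells $P$ with $P-P\subset\eta(V-V)$. Call an ordered pair of cells $(P,Q)$ *heavy* if $\omega_z(E_P\times E_Q)\ge\lambda/(2k^2)$.

Let $X$ be the union of the cells that occur in heavy pairs. Then $\omega_z(E_X\times E_X)>r_M(z)$, so $|\operatorname{conv}X|\ge M$. Put $\ell=\operatorname{diam}X$. By (3), $V$ lies in a strip of width $4M/\operatorname{diam}V$. Hence $M\le4M\ell/\operatorname{diam}V$, that is, $\operatorname{diam}V\le4\ell$.

Call $x,x^*\in X$ *partners* if they lie in the two cells of a heavy pair, in either order. We claim that there are $x_1,x_2\in X$ with partners $x_1^*,x_2^*$ such that
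$$|x_1-x_2|\ge\ell/3,\qquad|x_1^*-x_2^*|\ge\ell/3 .$$
Start with two points at distance $\ell$ and any partners. If the partners are closer than $\ell/3$, then one of the two points, say $x$, satisfies $|x-x^*|\ge\ell/3$. In that case take $(x_1,x_1^*)=(x,x^*)$ and $(x_2,x_2^*)=(x^*,x)$. This proves the claim.

Let $x_3\in X$ be farthest from the line $x_1x_2$, and let $x_3^*$ be a partner. Since $|\operatorname{conv}X|\ge M$, this distance is at least $M/(2\ell)$. Hence
$$|\det(x_2-x_1,\,x_3-x_1)|\ge M/6 .$$
Moving the points within their cells changes this determinant by $O(\eta M)$, and changes distances by $O(\eta\ell)$.

Label the three heavy pairs so that $v(q_i)$ lies in the cell of $x_i$ and $v(p_i)$ in the cell of $x_i^*$. For small $\eta$ we obtain a set of triples of pairs, of $\omega_z^{\otimes3}$-measure $\gtrsim\lambda^3$, on which all six gradients lie in $V$ and
$$D(q_1,q_2,q_3)\ge M/7,\qquad s:=|v(p_1)-v(p_2)|\ge\tfrac1{16}\operatorname{diam}V .$$

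Let $R(p_1,p_2)$ be the rectangle centred at $v(p_1)$, with half-length $16s$ in the direction of $v(p_2)-v(p_1)$ and half-width $4M/s$. It has area $256M$, and by (3) it contains $V$. Its definition involves neither $z$ nor $V$.

For each labelling, let $\mathcal S$ be the set of triples of pairs from $E$ such that
$$D(q_1,q_2,q_3)\ge M/7,\qquad v(p_3),v(q_1),v(q_2),v(q_3)\in R(p_1,p_2).$$
We have shown that, for almost every $z$,
$$(r_{2M}(z)-r_M(z))^3\lesssim\sum_{\text{labellings}}\omega_z^{\otimes3}(\mathcal S).$$

Now apply (4). Fix $p_1,p_2,p_3$. The affine map taking $R(p_1,p_2)$ to $[-1,1]^2$ acts linearly on the vectors $(-v,1)$. So Lemma 2(b) shows that only $O(1)$ points $z$ contribute, and each contributes at most $7/M$. For fixed $p_1,p_2$, the point $p_3$ ranges over a set of measure at most $\theta(256M)$. Since $|E|\le1$, the lemma follows. ∎

**Proposition 5.** *We have $\int r^{5/2}\lesssim1$. Moreover, for $M\ge1$,*
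$$\int r^2\lesssim\big(\theta(M)+M^{-1/6}\big)^{1/3}.$$

*Proof.* Write $r=r_M+\sum_{j\ge0}(r_{2^{j+1}M}-r_{2^jM})$. Lemmas 3 and 4 give, for every $M>0$,
$$\int_Fr\lesssim\theta(M)+M^{-1/2}|F|+|F|^{2/3}\sum_{j\ge0}\min\big(1,(2^jM)^{-1}\big)^{1/3}.$$
Take $F=\{r>t\}$, so that $|F|\le1/t$.

For $t\ge1$ and $|F|>0$, choose $M=|F|^{2/3}$. Then $t|F|\lesssim|F|^{2/3}\log(2/|F|)$, whence $|F|\lesssim t^{-11/4}$. Together with $\int r\le1$, this proves the first assertion.

For the second, take $t=M^{-1/4}$. Then $\int_Fr\lesssim\theta(M)+M^{-1/6}$, and Hölder's inequality gives
$$\int r^2\le t+\Big(\int_Fr\Big)^{1/3}\Big(\int r^{5/2}\Big)^{2/3}.\qquad∎$$

## 4. Two levels of curvature and the proof of Theorem A

Replacing $\phi(\xi)$ by $\lambda\phi(A^{-1}\xi)$ plus a linear function, where $\lambda>0$, applies a linear map $L$ to the graph. It multiplies $H$ by $\lambda^2|\det A|^{-2}$ and $\mu$ by $|\det L|^{1/2}$. These two factors can be prescribed freely. Each density $\rho$ becomes $\rho\circ L^{-1}$. With both factors equal to $1$, we can still apply any area-preserving affine map to the gradients.

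Say that $E$ has *type $(h,m)$* if $h\le H<2h$ on $E$ and $\mu(E)\le m$. After rescaling to $h=m=1$ we have $\rho_E\le\sqrt2\,r$. Proposition 5 therefore gives
$$\int\rho_E^s\lesssim m^2\qquad(1\le s\le5/2).\tag{5}$$
In particular $\|u_E\|_4\lesssim m^{1/2}$. By Hölder's inequality, for $G\subset E\times E$,
$$\|\rho[G]\|_2\lesssim m\big((\mu\times\mu)(G)/m^2\big)^{1/6}.\tag{6}$$

For $M\ge1$ there is also a partition $E=E^0\cup E^1\cup\dots\cup E^J$ with $J\le M$ such that
$$\begin{gathered}\|u_{E^0}\|_4\lesssim M^{-1/72}m^{1/2},\\ v(E^j)\text{ lies in a convex set of area at most }Mh^{3/4}m\quad(j\ge1).\end{gathered}\tag{7}$$
To see this, rescale to $h=m=1$. Repeatedly remove from the remaining set a piece of the form $E_V$, with $V$ convex, $|V|\le M$ and $|E_V|>1/M$. This stops after at most $M$ steps. The remainder $E^0$ has $\theta(M)\le1/M$, and Proposition 5 applies to it.

**Proposition 6.** *There is $c>0$ such that, if $E_i$ has type $(h_i,m_i)$ for $i=1,2$, then*
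$$\int\rho_{E_1}\rho_{E_2}\lesssim m_1m_2\min\Big(\frac{m_1}{m_2},\frac{m_2}{m_1},\frac{h_1}{h_2},\frac{h_2}{h_1}\Big)^c .$$

Theorem A follows from this and Lemma 1, with exponent $2$ and $\Omega_k=\{2^k\le H<2^{k+1}\}$.

*Proof.* By (5),
$$\int\rho_{E_1}\rho_{E_2}\le\|\rho_{E_1}\|_{5/3}\|\rho_{E_2}\|_{5/2}\lesssim m_1^{6/5}m_2^{4/5},$$
and symmetrically. This gives the decay in the ratio of the masses.

For the decay in curvature, normalize so that $h_2=m_2=1$, $h_1=K^{-4}$ and $m_1=m$. We may assume that $K$ is large. By the first step we may also assume that $m\le K^{1/2}$. Put $\delta=K^{-1/100}$, and let $M\in[1,K]$ be a parameter.

Decompose both sets as in (7). Let $A=E_1^j$ and $B=E_2^k$ with $j,k\ge1$. We shall prove
$$\int\rho_A\rho_B\lesssim M^C\delta^{1/24}m .\tag{8}$$
Together with (5) and (7), this gives
$$\|u_{E_1}u_{E_2}\|_2\lesssim m^{1/2}\big(M^{-1/72}+M^C\delta^{1/48}\big).$$
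Taking $M$ to be a sufficiently small power of $K$ then completes the proof.

*Normalization.* After an area-preserving affine change of the gradients, $|N|\lesssim M^{1/2}$ on $B$. Thus
$$Y(c,e):=N(c)\times N(e)$$
has length at most $R=CM$ on $B\times B$.

The set $v(A)$ lies in a convex set of area at most $MK^{-3}m\le MK^{-2}$, hence in a strip of width $O(M^{1/2}/K)$. Put $\nu=N/|N|$. Then there is a unit vector $w$ with
$$|w\cdot\nu(a)|\le\delta^3\qquad(a\in A).\tag{9}$$

*Exceptional pairs.* For unit vectors write $\operatorname{dist}(x,y)=\min|x\pm y|$. Call a unit vector $x$ *popular* if
$$\mu\{a\in A:\operatorname{dist}(\nu(a),x)\le\delta\}>\delta^{1/4}m .$$
Choose a maximal set of popular vectors with mutual distances greater than $2\delta$. It has at most $\delta^{-1/4}$ elements. Add a unit vector $x_0\perp w$ to it, and call the result $P$.

Call $(a,b)\in A^2$ *bad* if $\nu(a)$ is not popular and $\operatorname{dist}(\nu(a),\nu(b))\le\delta$. These pairs have $\mu\times\mu$ measure at most $\delta^{1/4}m^2$.

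Call $(c,e)\in B^2$ *bad* if $|x\cdot Y(c,e)|\le3R\delta$ for some $x\in P$. For a unit vector $x$, the expression $x\cdot Y(c,e)$ is a polynomial of degree at most two in $(v(c),v(e))$, with a coefficient of size $\gtrsim1$. By (2) and the standard sublevel set estimate for polynomials, each $x$ accounts for measure $O(M^C\delta^{1/2})$. So the bad pairs in $B^2$ have measure $O(M^C\delta^{1/4})$.

By (5) and (6), the terms of $\int\rho_A\rho_B$ involving a bad pair contribute $O(M^C\delta^{1/24}m)$.

*Transversality.* Suppose that neither $(a,b)$ nor $(c,e)$ is bad, and put $Y=Y(c,e)$. We claim that
$$\max(|\nu(a)\cdot Y|,\ |\nu(b)\cdot Y|)\ge2\delta^3.\tag{10}$$
If $\nu(a)$ is popular, it is within distance $2\delta$ of $P$, so $|\nu(a)\cdot Y|\ge R\delta$. Otherwise $\operatorname{dist}(\nu(a),\nu(b))>\delta$. By (9) we can then write
$$x_0=\alpha\nu(a)+\beta\nu(b)+O(\delta^2),\qquad|\alpha|,|\beta|\lesssim\delta^{-1}.$$
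Since $|x_0\cdot Y|>3R\delta$, the left side of (10) is $\gtrsim\delta^2$. This proves (10), because $\delta$ is small.

Partition $B$ into $O(M^C\delta^{-6})$ sets $B_i$ so that $Y$ varies by at most $\delta^3$ on each $B_i\times B_j$. Let $A_{ij}$ be the set of $a\in A$ such that $|\nu(a)\cdot Y|\ge\delta^3$ throughout $B_i\times B_j$. By (10), the remaining part of $\int\rho_A\rho_B$ is at most
$$\sum_{i,j}\int\big(\rho[A\times A_{ij}]+\rho[A_{ij}\times A]\big)\,\rho[B_i\times B_j].\tag{11}$$

Apply (4) to one pair from $A\times A_{ij}$ and two pairs from $B_i\times B_j$. Label them so that $q_1\in A_{ij}$, $q_2\in B_i$ and $q_3\in B_j$. Then $D(q_1,q_2,q_3)\ge\delta^3$. By Lemma 2(b), there are $O(M\delta^{-3})$ solutions for each $(p_1,p_2,p_3)$.

Since $H^{1/4}\approx K^{-1}$ on $A$, we have $|A|\le Km$, and
$$\int\rho[A\times A_{ij}]\,\rho[B_i\times B_j]^2\lesssim K^{-2}M\delta^{-6}|A||B|^2\le M\delta^{-6}m/K .$$
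The same holds with $A_{ij}\times A$ in place of $A\times A_{ij}$.

Using Cauchy–Schwarz, $\int\rho_A\le m^2$ and $m\le K^{1/2}$, each term of (11) is $O(mM^{1/2}\delta^{-3}K^{-1/4})$. Hence the sum (11) is
$$\lesssim mM^C\delta^{-15}K^{-1/4}=mM^C\delta^{10}.$$
This proves (8). ∎

## 5. Proof of Theorem B

Let $B$ now denote the open unit ball of $\mathbb R^n$. For a smooth, strictly convex $\phi:\mathbb R^n\to\mathbb R$, put
$$d(\xi,\zeta)=\phi(\zeta)-\phi(\xi)-\nabla\phi(\xi)\cdot(\zeta-\xi),\qquad S(\xi,h)=\{\zeta:d(\xi,\zeta)<h\}.$$
The *sections* $S(\xi,h)$ are bounded and convex. For $\lambda\ge1$, convexity gives
$$S(\xi,\lambda h)-\xi\subset\lambda(S(\xi,h)-\xi).\tag{12}$$
We use two hypotheses. The first is the following, for some $k\ge2$.

**(D1)** $d(\xi,\xi+\lambda y)\le C|\lambda|^kd(\xi,\xi+y)$ for all $\xi,y$ and all real $\lambda$ with $|\lambda|\ge1$.

By (D1) with $\lambda=-1$, (12) and John's theorem, there are invertible matrices $A=A_{\xi,h}$ with
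$$\xi+cAB\subset S(\xi,h)\subset\xi+AB .$$
Put $\psi_{\xi,h}(y)=h^{-1}d(\xi,\xi+A_{\xi,h}y)$.

**(D2)** On each fixed ball, each derivative of $\psi_{\xi,h}$ is bounded uniformly in $\xi\in\mathbb R^n$ and $0<h\le1$.

**Proposition 7.** *Under (D1) and (D2), inequality (1) holds for $\Omega=S(0,1)$. The constant depends only on $n$ and the constants in (D1) and (D2).*

### 5.1. Reduction to Proposition 7

*Polynomials.* Let $\phi$ be convex of degree at most $k$, with $H\not\equiv0$. The polynomial $g(t)=d(\xi,\xi+ty)$ satisfies $0\le g\le g(1)$ on $[0,1]$. So its coefficients are $O_k(g(1))$, which gives (D1).

If $g(1)=0$ for some $y\ne0$, then $\phi$ is affine on a line. By convexity it is then affine on all parallel lines, so $H\equiv0$. Thus $\phi$ is strictly convex.

Each $\psi_{\xi,h}$ is a polynomial of degree at most $k$ bounded by $1$ on $cB$, which gives (D2). Apply Proposition 7 to $\phi/h_0$, use the affine invariance of (1), and let $h_0\to\infty$. This proves part 2 of Theorem B.

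*Finite type.* By compactness and dilation, it suffices to prove (1) near $0$ for a smooth convex $\phi$ on $4B$ that satisfies
$$\sum_{j=2}^k|\partial_\omega^j\phi|\ge c\qquad\text{for all unit vectors }\omega.\tag{13}$$

Choose $\chi\in C_c^\infty(3B)$ equal to $1$ on $2B$. Choose a smooth convex $g$ that vanishes on $(-\infty,1]$, has $g'>0$ on $(1,\infty)$, and is affine on $[4,\infty)$. Replace $\phi$ by $\chi\phi+\Lambda g(|\xi|^2)$ with $\Lambda$ large.

The new function is convex and agrees with the old one on $\bar B$. Its Hessian is positive definite outside $\bar B$ and constant outside $3B$. Hence (13) holds on $\mathbb R^n$, and all derivatives of order at least two are bounded.

Put $Q(t)=\sum_{j=2}^k|\partial_\omega^j\phi(\xi)||t|^j$. The function $d(\xi,\xi+t\omega)$ is monotone on each side of $t=0$. Taylor's theorem, (13) and the equivalence of norms on polynomials therefore show that it is comparable to $Q(t)$ for $|t|\le t_0$, with $t_0$ small. For $|t|\ge t_0$ it is comparable to $t^2$. Thus
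$$d(\xi,\xi+t\omega)\approx\min(Q(t),t^2),$$
which gives (D1).

It also gives $\|A_{\xi,h}\|\lesssim h^{1/k}$ for $h\le1$. So the derivatives of $\psi_{\xi,h}$ of order at least $k$ are uniformly bounded. Since $0\le\psi_{\xi,h}\le1$ on $cB$, Taylor's theorem bounds the lower derivatives too. This is (D2), and part 1 of Theorem B follows from Proposition 7.

### 5.2. Geometry of sections

The following facts are familiar from [BNW, CG]. We derive them from (D1).

By (D1), $\psi_{\xi,h}(y)\lesssim(1+|y|)^k$. Being convex, the functions $\psi_{\xi,h}$ are therefore uniformly Lipschitz on $B$. It follows that $d(\zeta,\zeta')\lesssim h$ for $\zeta,\zeta'\in S(\xi,h)$. So $d$ is symmetric and satisfies the triangle inequality, both up to constants. With (12), this shows that $A_{\xi,h}^{-1}A_{\zeta,h}$ and its inverse are bounded whenever $d(\xi,\zeta)\lesssim h$.

For $g(t)=d(\xi,\xi+ty)$ and $t>0$, we have
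$$tg'(t)-g(t)=d(\xi+ty,\xi)\ge c_0g(t)$$
for some $c_0\in(0,1)$. So $g(t)/t^{1+c_0}$ is increasing. Combining this with (D1) and the bound $\psi_{\xi,h}\ge1$ on $\partial B$ gives
$$\psi_{\xi,h}(y)\gtrsim\min(|y|^k,\ |y|^{1+c_0}).\tag{14}$$

For $j\ge0$ and $h=2^{-j}$, let $\Xi_j$ be a maximal set whose distinct points satisfy $d(\xi,\zeta)+d(\zeta,\xi)\ge h$. The sections $S(\xi,h)$ with $\xi\in\Xi_j$ cover $\mathbb R^n$, and the sections $S(\xi,ch)$ are disjoint. By (12) and comparison of volumes, a section of height $\lambda h$, $\lambda\ge1$, contains $O(\lambda^n)$ points of $\Xi_j$.

Normalizing bump functions therefore gives a nonnegative partition of unity $\{\chi_{j,\xi}\}_{\xi\in\Xi_j}$. The functions $\chi_{j,\xi}(\xi+A_{\xi,h}\,\cdot)$ are supported in $2B$ and have uniformly bounded derivatives.

We also need a counting estimate. For some $C_1$, all $u\in\mathbb R^n$ and all $\lambda\ge1$,
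$$\#\{\xi\in\Xi_j:\ |A_{\xi,h}^{\mathsf T}(\nabla\phi(\xi)-u)|\le\lambda h\}\lesssim\lambda^{C_1}.\tag{15}$$
Indeed, let $\xi,\zeta$ belong to this set, with $s=d(\xi,\zeta)/h\ge1$. By (14),
$$s\le\frac{(\nabla\phi(\zeta)-\nabla\phi(\xi))\cdot(\zeta-\xi)}h\le\lambda\big(|A_{\xi,h}^{-1}(\zeta-\xi)|+|A_{\zeta,h}^{-1}(\zeta-\xi)|\big)\lesssim\lambda s^{1/(1+c_0)} .$$
So $s\lesssim\lambda^C$, and (15) follows.

### 5.3. Weights with vanishing moments

Write $p=p_n$ and
$$W_j(\xi)=\big(2^{jn}|S(\xi,2^{-j})|^2\big)^{-1/(n+2)} .$$
Let $\chi(\zeta)=\chi_*(A_{0,1}^{-1}\zeta)$, where $\chi_*\in C_c^\infty(2B)$ is nonnegative and equals $1$ on $B$. Fix a Schwartz function $f$. For functions $b$ on $\mathbb R^n$ and $\gamma$ on $\mathbb R$, define
$$[b,\gamma]_j=\iint|\hat f(\zeta,\phi(\zeta)+2^{-j}s)|^2\,\chi(\zeta)\,b(\zeta)\,\gamma(s)\,ds\,d\zeta .$$
Fix an integer $L\ge C_1$.

**Lemma 8.** *Let $b_j=\sum_{\xi\in\Xi_j}c_{j,\xi}\chi_{j,\xi}$ with $|c_{j,\xi}|\lesssim W_j(\xi)$. Let $\gamma\in C_c^\infty(0,\infty)$ satisfy $\int s^l\gamma(s)\,ds=0$ for $0\le l\le L$. Then, uniformly over finite sets $\mathcal J$ of indices,*
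$$\Big|\sum_{j\in\mathcal J}[b_j,\gamma]_j\Big|\lesssim_\gamma\|f\|_p^2 .$$

*Proof.* The sum equals $\int|\hat f|^2\sum_{j,\xi}m_{j,\xi}$, where
$$m_{j,\xi}(\zeta,\tau)=c_{j,\xi}\,\chi(\zeta)\chi_{j,\xi}(\zeta)\,2^j\gamma\big(2^j(\tau-\phi(\zeta))\big).$$
Only finitely many terms are nonzero. Put $V_{j,\xi}=2^{-j}|S(\xi,2^{-j})|$, and consider the analytic family of multipliers
$$m^z=\sum_{j,\xi}V_{j,\xi}^{\frac2{n+2}-z}\,m_{j,\xi}.$$

We have $|m_{j,\xi}|\lesssim2^jW_j(\xi)=V_{j,\xi}^{-2/(n+2)}$. The supports have bounded overlap, because $\gamma$ is compactly supported in $(0,\infty)$. Hence $\|m^z\|_\infty\lesssim1$ when $\operatorname{Re}z=0$.

To estimate the kernel at $(x,t)\in\mathbb R^n\times\mathbb R$, put $T=2^{-j}t$ and $A=A_{\xi,2^{-j}}$. Integrate in $\tau$, and substitute $\zeta=\xi+Ay$. Up to an additive constant, the phase becomes
$$y\cdot A^{\mathsf T}(x+t\nabla\phi(\xi))+T\psi_{\xi,2^{-j}}(y).$$
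The amplitude $(\chi\chi_{j,\xi})(\xi+Ay)$ has bounded derivatives, since $A_{0,1}^{-1}A$ is bounded whenever the amplitude is not identically zero.

Move the factor $e^{2\pi iT\psi}$ into the amplitude and integrate by parts $L+1$ times, using (D2). This gives
$$|\check m_{j,\xi}(x,t)|\lesssim V_{j,\xi}^{n/(n+2)}\,\frac{|\check\gamma(T)|\,(1+|T|)^{L+1}}{\big(1+|A^{\mathsf T}(x+t\nabla\phi(\xi))|\big)^{L+1}} .$$
The kernel vanishes at $t=0$. For $t\ne0$, (15) shows that at most $O(\lambda^{C_1}(1+|T|^{-1})^{C_1})$ points $\xi\in\Xi_j$ satisfy $|A^{\mathsf T}(x+t\nabla\phi(\xi))|\le\lambda$. Summing over dyadic $\lambda\ge1$, we obtain for $\operatorname{Re}z=1$
$$|\check m^z(x,t)|\lesssim\sum_j|\check\gamma(2^{-j}t)|\,(1+|2^{-j}t|)^{L+1}\big(1+|2^{-j}t|^{-1}\big)^{C_1}\lesssim1 .$$
The last step uses that $\check\gamma$ is a Schwartz function and is $O(|T|^{L+1})$ at $0$.

Thus $m^z(D)$ is bounded $L^2\to L^2$ on $\operatorname{Re}z=0$ and $L^1\to L^\infty$ on $\operatorname{Re}z=1$. Stein's interpolation theorem at $z=2/(n+2)$ gives the $L^p\to L^{p'}$ bound, and the lemma follows. ∎

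We also need a crude bound for single terms. If $|b|\lesssim W_0(0)$ on $\operatorname{supp}\chi$ and $\gamma\in C_c^\infty$, then
$$|[b,\gamma]_j|\lesssim_{j,\gamma}\|f\|_p^2.\tag{16}$$
Indeed, the corresponding multiplier has $L^{(n+2)/2}$ norm $\lesssim_{j,\gamma}W_0(0)|S(0,1)|^{2/(n+2)}=1$. So (16) follows from the Hölder and Hausdorff–Young inequalities.

### 5.4. Proof of Proposition 7

Put $w=H^{1/(n+2)}$. For $h=2^{-i}$ and $A=A_{\xi,h}$,
$$w(\xi+Ay)=\big(h^n|\det A|^{-2}\det D^2\psi_{\xi,h}(y)\big)^{1/(n+2)}.$$
By (D2), it follows that $w(\xi)\lesssim W_i(\xi)$ and that, for $|y|\lesssim1$,
$$|w(\xi+Ay)-w(\xi)|\lesssim W_i(\xi)|y|^{1/(n+2)}.$$

Set $\varepsilon=1/(k(n+2))$ and
$$a_j(\xi)=\min_{0\le i\le j}2^{-\varepsilon(j-i)}W_i(\xi).$$
Suppose that $d(\xi,\zeta)\lesssim2^{-j}$. By (14), $|A_{\xi,2^{-i}}^{-1}(\zeta-\xi)|\lesssim2^{-(j-i)/k}$ for each $i\le j$. Therefore
$$|w(\zeta)-w(\xi)|\lesssim a_j(\xi),\qquad a_j(\zeta)\approx a_j(\xi).$$
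By definition, $a_j\le W_j$, and $a_j\le2^{-\varepsilon m}a_{j-m}$ for $0\le m\le j$.

Define
$$w_j=\sum_{\xi\in\Xi_j}w(\xi)\chi_{j,\xi},\qquad b_j=\sum_{\xi\in\Xi_j}a_j(\xi)\chi_{j,\xi}.$$
Lemma 8 and (16) apply to both sequences. Moreover $b_j\approx a_j$, so
$$|w_j-w|\lesssim b_j,\qquad0\le b_j\le C2^{-\varepsilon m}b_{j-m},\tag{17}$$
with $C$ independent of $m$.

*Step 1: a positive majorant for the errors.* Fix a nonnegative $\beta_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. We claim that, uniformly in $J$,
$$X_J:=\sum_{j=0}^J[b_j,\beta_0]_j\lesssim\|f\|_p^2 .\tag{18}$$

For $m\ge1$ choose $\beta_m\in C_c^\infty(1,2)$ with
$$\int s^l\beta_m(s)\,ds=2^{-ml}\int s^l\beta_0(s)\,ds\qquad(0\le l\le L).$$
Using a fixed family dual to the monomials, we can arrange that $|\beta_m|\le C\beta_0$ with $C$ independent of $m$.

The function $\gamma_m=\beta_0-2^{-m}\beta_m(2^{-m}\,\cdot)$ has vanishing moments of orders $0,\dots,L$. For $j\ge m$,
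$$[b_j,\beta_0]_j=[b_j,\gamma_m]_j+[b_j,\beta_m]_{j-m}.$$
Since $|\hat f|^2\ge0$, (17) bounds the last term by $C2^{-\varepsilon m}[b_{j-m},\beta_0]_{j-m}$. Sum over $j$, using Lemma 8 for the terms with $\gamma_m$ and (16) for $j<m$. This gives
$$X_J\le C_m\|f\|_p^2+C2^{-\varepsilon m}X_J .$$
Since $X_J$ is finite, a sufficiently large fixed $m$ proves (18).

*Step 2: reconstruction of the measure.* Choose $\beta\in C_c^\infty(1,2)$ with integral $1$ and vanishing moments of orders $1,\dots,L$. Then $\gamma=\beta-\frac12\beta(\cdot/2)$ has vanishing moments of orders $0,\dots,L$. Telescoping gives
$$[w_J,\beta]_J=[w_0,\beta]_0+\sum_{j=1}^J[w_j,\gamma]_j+\sum_{j=1}^J[w_j-w_{j-1},\beta]_{j-1}.$$
The first term is $O(\|f\|_p^2)$ by (16), and so is the second by Lemma 8. By (17), $|w_j-w_{j-1}|\lesssim b_{j-1}$. Hence the third term is $O(X_J)$, which is controlled by (18).

Finally, (17) shows that $w_J\to w$ uniformly on $\operatorname{supp}\chi$. Letting $J\to\infty$, we obtain
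$$\int|\hat f(\zeta,\phi(\zeta))|^2\chi(\zeta)w(\zeta)\,d\zeta\lesssim\|f\|_p^2 .$$
Since $\chi=1$ on $S(0,1)$, this proves Proposition 7 and Theorem B. ∎
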